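# A closing lemma for braids of surface homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Katok showed that the entropy of a $C^{1+\alpha}$ surface diffeomorphism is carried by horseshoes. We prove a counterpart for homeomorphisms, in which the growth rate of the braid of finitely many orbits replaces the Lyapunov exponent. If $k$ orbits stay uniformly apart and their braid grows at rate $\chi$, there are periodic orbits whose braid has entropy at least $\chi-\varepsilon$, and they survive $C^0$ perturbation. The same is true when the orbits are driven by finitely many homeomorphisms composed in any order. We deduce a Berger–Wang formula for surface homeomorphisms. On the sphere, we obtain a universal lower bound for entropy in terms of spectral gap.

## 0 Introduction

By Thurston's theory, finitely many periodic orbits of a surface homeomorphism can force infinitely many others, at a rate determined by their braid (see [Bo]). Much less is known about what *non-periodic* orbits force. The model result is Handel's theorem [Ha2], which deduces a fixed point from the linking of finitely many orbits in the disk, and which Le Calvez [LeC] reproved using Brouwer theory. For a map isotopic to the identity, rotation vectors [LM, GuM] and transverse trajectories [LT] provide criteria for the existence of horseshoes.

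Non-periodic orbits also have a braid, which is infinite. Its growth rate has been used as a lower bound for topological entropy by Gambaudo and Pécou [GP] and by Thiffeault [T]. Is this growth rate always realized by periodic orbits? For $C^{1+\alpha}$ diffeomorphisms one can go through entropy, using Katok's horseshoes [Kat] and their braids [AM, Me]. For homeomorphisms this route is closed, since Rees [Re] constructed a minimal torus homeomorphism with positive entropy. We show that the answer is nevertheless yes for orbits that stay apart. The rate is sharp, and no assumption is made on regularity, invariant measure or isotopy class.

Let $M$ be a closed connected oriented surface. All homeomorphisms preserve orientation. Let $F\subset M$ be finite and non-empty, with at least four points if $M$ is the sphere, and fix an ideal triangulation of $M\setminus F$. For an essential simple closed curve $c$, let $|c|$ be its geometric intersection number with the union of the edges. For a mapping class $\beta$ of $(M,F)$, put $\|\beta\|=\sup_c|\beta c|/|c|$. If $f(F)=F$, put
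$$h(f,F)=\lim_{n\to\infty}\frac1n\log\|f^n\|.$$
This is the logarithm of the largest dilatation of a pseudo-Anosov component of $f$ relative to $F$, or $0$ if there is none. It is a lower bound for the topological entropy of $f$ and for the upper growth rate of its periodic points [FLP, Bo]. We set $h(f,F)=0$ for at most three points on the sphere.

Let $C_k$ be the space of $k$-tuples of distinct points of $M$, and let $x_*\in C_k$ enumerate $F$. Consider a finite set $S$ of homeomorphisms and a compact set $K\subset C_k$. Choose a compact set $E$ of homeomorphisms with $\{e(x_*):e\in E\}=K$. A *$K$-path* of length $n$ consists of $e_0,\dots,e_n\in E$ and $f_0,\dots,f_{n-1}\in S$ such that
$$f_te_t(x_*)=e_{t+1}(x_*)\qquad(0\le t<n).$$
It is thus an orbit segment of $k$ points that stays in $K$, with a chart at each time. Its *braid* is the mapping class of $e_n^{-1}f_{n-1}\cdots f_0e_0$ relative to $F$. Define
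$$\chi(S,K)=\lim_{n\to\infty}\frac1n\log\max\{\|\beta\| : \beta\text{ is the braid of a $K$-path of length }n\},$$
with $\chi(S,K)=0$ if the lengths of $K$-paths are bounded. The limit exists by submultiplicativity. It does not depend on the triangulation. Nor does it depend on $E$, because a compact set of homeomorphisms fixing $F$ meets only finitely many isotopy classes.

**Theorem 0.1** *Suppose that $0<a<\chi(S,K)$. There is a word $w$ in the elements of $S$, of length $|w|\geq1$, which has a finite set $P$ of fixed points with*
$$h(w,P)>a\,|w|.$$
*The same word still has such a set of fixed points after any sufficiently $C^0$-small perturbation of the elements of $S$.*

**Remarks**

(1) Take $S=\{f\}$ and $k$ points whose forward orbits stay at distance at least $\delta>0$ from one another at all times. If their braid grows at a rate greater than $a$, then $f$ has a finite invariant set $P$ with $h(f,P)>a$, and so does every homeomorphism close to $f$. By Rees's example, $\chi$ cannot be replaced by topological entropy.

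(2) Karlsson and Mohammadpour [KM] approximate the top exponent of a mapping class cocycle by periodic data, assuming a closing property for the base dynamics. Here no such property is available. Producing the periodic points is the main difficulty, and they need not lie near the given orbits.

(3) The proof uses the compactness of $K$ in an essential way. We make no claim about orbits that come arbitrarily close to each other.

Define
$$h_{\rm per}(S)=\sup\{h(w,P)/|w| : w\text{ a word in }S,\ P\subset{\rm Fix}(w)\text{ finite and non-empty}\},$$
with $\sup\emptyset=0$. Our first application is the analogue of the Berger–Wang formula [BW] for the joint spectral radius of matrices.

**Theorem 0.2** *We have $\sup_{k,K}\chi(S,K)=h_{\rm per}(S)$. This quantity is lower semicontinuous in $S$ for the $C^0$ topology.*

*Proof.* If $w$ fixes $P$ pointwise, let $K$ consist of the images of an enumeration of $P$ under the initial subwords of $w$. Then $\chi(S,K)\ge h(w,P)/|w|$. Theorem 0.1 gives the reverse inequality and the semicontinuity. ∎

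In particular, if every element of a finitely generated group has zero entropy, then braids of separated orbits grow subexponentially, *uniformly over all words*. This uniformity has ergodic consequences.

Let $M=S^2$ and let $\nu$ be a probability measure on $S$. Let $m$ be a $\nu$-stationary probability measure on $C_4$ that is invariant under permutations of the four points. Its spectral gap is
$${\rm gap}(\nu,m)=\inf\Big\{\tfrac12\sum_{f\in S}\nu(f)\int|\varphi\circ f-\varphi|^2dm\ :\ \int\varphi\,dm=0,\ \int\varphi^2dm=1\Big\}.$$

**Theorem 0.3** *There is a universal constant $c>0$ such that, for every finite symmetric set $S$ of homeomorphisms of $S^2$ and all $\nu,m$ as above,*
$$h_{\rm per}(S)\ge c\sqrt{{\rm gap}(\nu,m)}.$$
*Consequently, suppose that a countable group of homeomorphisms of $S^2$ preserves a non-atomic probability measure $\mu$, and that its representation on $L^2_0(\mu)$ is non-amenable. Then some element has a pseudo-Anosov component relative to a finite set of fixed points, and so has positive entropy.*

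Section 1 collects facts on laminations and ends with the plan of the proof of Theorem 0.1, which occupies Sections 2 to 6. Theorem 0.3 is proved in Section 7.

We write $M_*=M\setminus F$. The distance between two homeomorphisms is the larger of their uniform distance and that of their inverses. A homeomorphism *fixes* $F$ if it fixes each point of $F$. We let such a homeomorphism act on curves and laminations through its mapping class.

## 1 Background on measured laminations

Give $M_*$ a complete hyperbolic metric of finite area, and make the edges of the triangulation geodesic. Let $ML$ be the space of compactly supported measured geodesic laminations. The function $|\cdot|$ and the intersection number $i$ extend continuously to $ML$. The set of *unit* laminations, those with $|\ell|=1$, is compact, so
$$i(\ell,\ell')\le C|\ell||\ell'|.$$
For a connected essential subsurface $Y$, let $ML(Y)$ be the closed set of laminations carried by $Y$ that contain no boundary curve of $Y$. Let $\|\beta\|_Y$ be the maximum of $|\beta\ell|$ over unit $\ell\in ML(Y)$.

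We use the following classical facts [FLP].

* A lamination is a finite sum of minimal ones. Whether $i(\ell,\ell')$ vanishes depends only on the supports.
* A minimal lamination $\ell$ that is not a closed curve has no atoms and fills a connected subsurface $Y(\ell)$. A non-zero $\ell'\in ML(Y(\ell))$ with $i(\ell,\ell')=0$ has the same support as $\ell$.
* If $Y$ carries a lamination, a mapping class of $Y$ with no periodic non-peripheral curve is pseudo-Anosov.

We also use the theorem of Gardiner and Masur [GaM]. Regard the interior of $Y$ as a punctured surface. Taking vertical and horizontal foliations is then a homeomorphism from the space of marked non-zero integrable quadratic differentials onto the space of pairs in $ML(Y)$ that jointly fill $Y$.

**Lemma 1.1** *For every $Y$, including $Y=M_*$, there is $C_Y$ such that $\|\beta^{-1}\|_Y\le C_Y\|\beta\|_Y$ whenever $\beta Y=Y$.*

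*Proof.* Let $c_1,\dots,c_p$ be curves that fill $Y$. By compactness, $|\ell|\le C\sum_j i(\ell,c_j)$ on $ML(Y)$. Hence
$$|\beta^{-1}\ell|\le C\sum_j i(\ell,\beta c_j)\le C_Y|\ell|\,\|\beta\|_Y.\qquad∎$$

Lift the triangulation to the universal cover $\widetilde M_*$, and call its ideal vertices *cusps*. For $\ell\in ML$, let $d_\ell(c,c')$ be the transverse measure of the set of lifted leaves separating the cusps $c$ and $c'$. This is a pseudo-metric. It satisfies $d_{g\ell}(\tilde gc,\tilde gc')=d_\ell(c,c')$ for every lift $\tilde g$ of a homeomorphism $g$ fixing $F$. Moreover,
$$d_\ell(c,c')\le p\,|\ell|\quad\text{if $c$ and $c'$ are joined by a path of $p$ edges.}\tag{1}$$

Fix disjoint open disks $U_1,\dots,U_k$ around the points of $F$. We take them so small that each component of the preimage of $U_i\setminus F$ meets only triangles having the corresponding cusp as a vertex.

**Lemma 1.2** *Let $\mathcal G$ be a compact set of homeomorphisms fixing $F$. There is an integer $B$ with the following property, for every $g$ that fixes $F$ and is close enough to $\mathcal G$, and every lift $\tilde g$. If $c$ is a vertex of a triangle containing a point $\tilde y$, and $c'$ is a vertex of a triangle containing $\tilde g(\tilde y)$, then $\tilde gc$ and $c'$ are joined by at most $B$ edges.*

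*Proof.* It suffices to work near one element $g_0\in\mathcal G$. If $\tilde y$ projects close enough to $F$, the first triangle has a vertex $c_0$ such that $\tilde gc_0$ is a vertex of the second. Two edges then suffice.

Otherwise, up to deck transformations, $\tilde y$ lies in a fixed compact set, and $\tilde g$ is close on that set to a fixed lift of $g_0$ and acts on the cusps as that lift does. Only finitely many pairs $(\tilde gc,c')$ can then occur. ∎

Here is the plan of the proof of Theorem 0.1. In Section 2 we find a stationary $K$-path carrying two transverse laminations, one contracted and one expanded at rate $\chi$. In Section 3 we show that a long, almost closed segment of this path has a pseudo-Anosov component. In Section 4 we find a horseshoe in that component, at a definite flat distance from the punctures.

We then close the segment by a perturbation supported in small disks around the $k$ points. As in the proof of Franks' lemma (see [Fr] and [LeC, Proposition 1.3]), what matters is that the perturbation is not responsible for the periodic points obtained. This is proved in Section 5: the Nielsen classes of the horseshoe avoid the disks. In Section 6 we transfer the braid to the unperturbed map.

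## 2 Construction of two transverse laminations

From now on $\chi=\chi(S,K)>0$. For a $K$-path, put $g_t=e_{t+1}^{-1}f_te_t$. These homeomorphisms fix $F$ and range in a compact set $\mathcal G$, so their mapping classes take finitely many values.

Let $\Omega$ be the compact space of sequences $\omega=(e_t,f_t,\ell^s_t,\ell^u_t)_{t\in\mathbb Z}$ such that:

* $(e_t,f_t)$ is a bi-infinite $K$-path;
* $\ell^s_t$ and $\ell^u_t$ are unit laminations;
* $g_t\ell^s_t$ is proportional to $\ell^s_{t+1}$, and $g_t\ell^u_t$ to $\ell^u_{t+1}$.

Let $T$ be the shift. Let $\beta_t(\omega)$, $t\in\mathbb Z$, be the cocycle of mapping classes defined by $\beta_0=1$ and $\beta_{t+1}=[g_t]\beta_t$. We write
$$\ell^s=\ell^s_0,\qquad \ell^u=\ell^u_0,\qquad s_t=|\beta_t\ell^s|,\qquad u_t=|\beta_t\ell^u|.$$

**Proposition 2.1** *There is an ergodic $T$-invariant probability measure on $\Omega$ for which, almost surely:*

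(i) *$\frac1t\log s_t\to-\chi$ and $\frac1t\log u_t\to\chi$ as $t\to\pm\infty$;*

(ii) *$\ell^s$ is minimal and fills a subsurface $Y(\omega)$, and $\ell^u\in ML(Y(\omega))$;*

(iii) *$i(\ell^s,\ell^u)>0$.*

The first two steps of the proof are Furstenberg's averaging argument. For the existence of a contracted lamination, compare Karlsson [Kar].

*Proof.* **The contracted lamination.** Let $\Omega'$ be defined like $\Omega$, but without the $\ell^u_t$. By Lemma 1.1, for every $n$ there are a $K$-path of length $n$, with braid $\beta$, and a unit $\ell$ such that $|\beta\ell|\le Ce^{-\chi n}$. A limit of the empirical measures along these finite sequences is an invariant measure on $\Omega'$ with $\int\log s_1\le-\chi$.

Lemma 1.1 also gives $\int\log s_1\ge-\chi$ for every invariant measure. Hence some ergodic measure $m'$ has $\int\log s_1\,dm'=-\chi$.

Each minimal component of $\ell^s$ decays at least as fast as $\ell^s$. Replace $\ell^s$ by a normalized component chosen uniformly at random, and pass again to an ergodic component. We may thus assume that $\ell^s$ is minimal. It is not a closed curve, since $|\beta c|\ge1$ for every curve $c$. So it fills a subsurface $Y(\omega)$, and $Y(T^t\omega)=\beta_tY(\omega)$.

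**The expanded lamination.** By Kingman's theorem, $\frac1n\log\|\beta_n\|_{Y(\omega)}$ converges almost surely and in $L^1$ to a constant, which is at most $\chi$. There are only countably many subsurfaces, so $Y(T^n\omega)=Y(\omega)$ for infinitely many $n$. For these $n$, Lemma 1.1 gives $\|\beta_n\|_Y\ge 1/(C_Ys_n)$. The constant is therefore $\chi$.

Choose measurably a unit $\ell^u\in ML(Y(\omega))$ with $|\beta_n\ell^u|\ge\frac12\|\beta_n\|_{Y(\omega)}$. This lifts $m'$ to $\Omega$. Average the lift over $n$ shifts, and take a limit as $n\to\infty$. We obtain an invariant measure that projects to $m'$ and has $\int\log u_1=\chi$.

The condition $\ell^u\in ML(Y(\omega))$ passes to the limit. Indeed, each $ML(Y)$ is closed, all the measures project to $m'$, and the indicator of $\{Y(\omega)=Y\}$ is a limit in $L^1(m')$ of continuous functions. Every invariant measure has $\int\log u_1\le\chi$, so almost every ergodic component satisfies (i) and (ii). Fix one.

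**Transversality.** Suppose that (iii) fails. By ergodicity, $\ell^s$ and $\ell^u$ then have the same support almost surely. For $r>0$, put
$$Q_r(\omega)=\sup\{\ell^u(J): J\text{ is a subarc of an edge and }\ell^s(J)\le r\}\in(0,1].$$

Fix $n$. Lift an edge, and pull it back by $\beta_n$ to a geodesic joining two cusps. The leaves separating these cusps form an ordered set $I$. The cusps are joined by a path of at most $p$ edges, where $p$ depends only on $n$. Every leaf of $I$ crosses one of these edges. The leaves of $I$ crossing a given edge form an interval, both in $I$ and among all the leaves crossing that edge. Thus $I$ is partitioned into at most $p$ intervals, each corresponding to a subarc of an edge.

An interval of $I$ whose $\ell^s_n$-measure is at most $r$ has $\ell^s$-measure at most $s_nr$. Cutting it into pieces, we get
$$Q_r(T^n\omega)\le p\,\lceil s_n\rceil\,u_n^{-1}\,Q_r(\omega).\tag{2}$$
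The same argument applies to $\beta_n^{-1}$. Hence $\log Q_r\circ T^n-\log Q_r$ is bounded, uniformly in $r$ and $\omega$. Being a bounded coboundary, it has integral zero.

The two transverse measures have the same null intervals. When $r$ is small, depending on $\omega$ and $n$, an interval of $\ell^s$-measure at most $s_nr$ meets at most two non-null members of the partition. We may then replace $p$ by $2$ in (2). Letting $r\to0$, Fatou's lemma gives
$$0\le\log2+\int\log\lceil s_n\rceil-\int\log u_n=o(n)-\chi n.$$
This is absurd for large $n$. ∎

## 3 Construction of a pseudo-Anosov class

Let $\kappa(\omega)$ be the minimum of $i(\ell,\ell^s)+i(\ell,\ell^u)$ over unit $\ell\in ML(Y(\omega))$. It is positive: if the first term vanishes, then $\ell$ has the support of $\ell^s$, and so the second term does not vanish. The function $\log\kappa\circ T-\log\kappa$ is bounded. By Birkhoff's theorem, $\log\kappa(T^t\omega)=o(|t|)$.

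Put $\varepsilon=\chi/8$. There is an almost surely finite measurable function $H$ such that, for all $t\in\mathbb Z$,
$$\kappa(T^t\omega)^{-1},\quad (s_te^{\chi t})^{\pm1},\quad (u_te^{-\chi t})^{\pm1}\quad\text{are at most } H(\omega)e^{\varepsilon|t|}.\tag{3}$$
By Poincaré recurrence, we can fix a typical $\omega$ and an infinite set $\mathcal N$ of positive integers along which
$$T^n\omega\to\omega,\qquad Y(T^n\omega)=Y(\omega)=:Y,\qquad H(T^n\omega)\text{ is bounded}.$$
From now on $n\in\mathcal N$ is large. Let $(\gamma_t)_{t\in\mathbb Z}$ be the cocycle obtained by repeating $g_0,\dots,g_{n-1}$ periodically. Thus $\gamma_t=\beta_t$ for $0\le t\le n$, and $\gamma_{t+n}=\gamma_t\beta_n$.

**Proposition 3.1** *For large $n\in\mathcal N$, the restriction of $\beta_n$ to $Y$ is pseudo-Anosov, with dilatation $\lambda_n\ge1/(2s_n)$. Let $\mu^s_n,\mu^u_n\in ML(Y)$ be the unit laminations with $\beta_n\mu^s_n=\lambda_n^{-1}\mu^s_n$ and $\beta_n\mu^u_n=\lambda_n\mu^u_n$. Then:*

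(i) *every limit $(\mu^s,\mu^u)$ of $(\mu^s_n,\mu^u_n)$ jointly fills $Y$, and $\mu^s$ is minimal and fills $Y$;*

(ii) *there is $L$, independent of $n$, such that for all $t\ge0$,*
$$|\gamma_t\mu^s_n|\le Le^{-\chi t/2},\qquad|\gamma_{-t}\mu^u_n|\le Le^{-\chi t/2}.$$

*Proof.* Write $I^s=i(\cdot,\ell^s)$ and $I^u=i(\cdot,\ell^u)$, and let $I^s_t,I^u_t$ be the same functions at $T^t\omega$. Then
$$I^s_t(\beta_t\ell)=I^s(\ell)/s_t,\qquad I^u_t(\beta_t\ell)=I^u(\ell)/u_t.\tag{4}$$
On unit laminations, $I^s_n\to I^s$ and $I^u_n\to I^u$ uniformly. On $ML(Y)$, the sum $I^s+I^u$ is comparable to $|\cdot|$.

Since $s_n\to0$ and $u_n\to\infty$, it follows from (4) that, for large $n$:

* $\beta_n$ maps the cone $\{I^s\ge I^u\}$ of $ML(Y)$ into itself, and multiplies $I^s$ there by at least $1/(2s_n)$;
* $\beta_n^{-1}$ maps the cone $\{I^u\ge I^s\}$ into itself, and multiplies $I^u$ there by at least $u_n/2$.

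So no non-peripheral curve of $Y$ is periodic. Hence $\beta_n$ is pseudo-Anosov on $Y$, and $\lambda_n\ge1/(2s_n)$.

Next, (4) gives
$$I^s(\mu^s_n)\le Cs_n/\lambda_n,\qquad I^u_n(\mu^u_n)\le C/(\lambda_nu_n).\tag{5}$$
In the limit, $I^s(\mu^s)=0$, so $\mu^s$ has the support of $\ell^s$. Also $I^u(\mu^u)=0$, so $I^s(\mu^u)>0$. This proves (i).

By (3), both bounds in (5) are $O(e^{-2(\chi-\varepsilon)n})$. For $0\le t\le n$, we get
$$|\beta_t\mu^s_n|\le\frac1{\kappa(T^t\omega)}\Big(\frac{I^s(\mu^s_n)}{s_t}+\frac{I^u(\mu^s_n)}{u_t}\Big)\le C'e^{\varepsilon t}\big(e^{-2(\chi-\varepsilon)n+(\chi+\varepsilon)t}+e^{-(\chi-\varepsilon)t}\big)\le 2C'e^{-\chi t/2}.$$
For $0\le t\le n$ we also have $\gamma_{-t}=\beta_{-t}(T^n\omega)$. The same computation, run backwards from $T^n\omega$ with the second bound in (5), gives the estimate for $\mu^u_n$. Both estimates extend to all $t\ge0$ because $\lambda_n\ge e^{\chi n/2}$. ∎

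We shrink $\mathcal N$ so that $(\mu^s_n,\mu^u_n)$ converges.

## 4 Construction of the model horseshoe

Regard the interior of $Y$ as a punctured surface. Let $q_n$ be the flat structure with vertical foliation $\mu^s_n$ and horizontal foliation $\mu^u_n$. The class $\beta_n$ is represented on it by an affine map $\phi_n$, which multiplies horizontal lengths by $\lambda_n$ and vertical lengths by $\lambda_n^{-1}$.

We say that a map has an *$N$-horseshoe* in a square $R$ if there are $N$ disjoint vertical strips $V_a\subset R$, of full height, that are sent by diagonal affine maps onto disjoint horizontal strips $H_a\subset R$, of full width.

**Lemma 4.1** *There are $\eta,c_0>0$ such that, for large $n\in\mathcal N$, the map $\phi_n$ has an $N$-horseshoe with $N\ge c_0\lambda_n$, in a square at $q_n$-distance at least $\eta$ from all zeros and punctures.*

*Proof.* By Proposition 3.1(i) and [GaM], $q_n$ converges to a flat structure $q$ whose vertical foliation is minimal and filling. Every infinite vertical half-leaf of $q$ is therefore dense. Its vertical saddle connections form a forest, each tree of which contains at most one puncture.

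Choose a regular point of $q$, and $\eta$ so small that, for $q$ and for $q_n$ with $n$ large, the square of side $10\eta$ centred at this point is embedded and contains no singularity. Let $R$ and $R'$ be the concentric $q_n$-squares of sides $\eta$ and $\eta/2$.

We claim that there is $L_1$ such that, for large $n$, every non-singular vertical segment of $q_n$ of length $L_1$ meets $R'$. Suppose not. Pass to a finite cover that is branched over every puncture with all local degrees at least two. There the flat metrics are locally CAT(0) and converge, and vertical segments are geodesics. Longer and longer segments avoiding $R'$ subconverge to a vertical geodesic ray of $q$, whose projection avoids an open set. The saddle connections still form a finite forest in the cover, so the ray contains an infinite half-leaf. This contradicts density.

Now $\phi_n^{-1}(R)$ is an embedded rectangle of width $\eta/\lambda_n$ and height $\eta\lambda_n$. On its central vertical segment, choose at least $c_0\lambda_n$ subsegments of length $L_1$, at distance at least $2\eta$ from one another and from the ends. Each of them meets $R'$, and so yields a strip of full height in $R\cap\phi_n^{-1}(R)$. These strips are disjoint, and their images have full width. ∎

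The next lemma says that a horseshoe is detected by the braid of its own periodic points. Statements of this kind appear in [AM, Appendix B] and [Me]. We give a direct proof of the version we need.

**Lemma 4.2** *Let $\Phi$ be a homeomorphism of $M$ with an $N$-horseshoe, where $N\ge6$. Let $P$ be the set of the $N^3$ points of the horseshoe that are fixed by $\Phi^3$. Then $h(\Phi,P)\ge\log(N-4)$.*

*Proof.* Let $V_{a_-},V_{a_+}$ be the leftmost and rightmost vertical strips, and $H_{b_-},H_{b_+}$ the lowest and highest horizontal strips. Call a letter *inner* if it is different from $a_\pm$ and $b_\pm$.

For $a$ inner, the thin strip $V_a\cap\Phi^{-1}(V_{a_\pm})$ contains a point of $P$ in $H_{b_-}$ and another in $H_{b_+}$. Join them within that strip by an arc $\Gamma_a^\pm$ that is a graph over the vertical coordinate and whose interior avoids $P$. Call these arcs *gates*. We have $\Phi(\Gamma^\pm_a)\subset V_{a_\pm}$, so the image of a gate is disjoint from all the gates.

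Let $\alpha$ be an arc in $M\setminus P$ with endpoints in $P$, and let $\tilde\alpha$ be a lift to the universal cover of $M\setminus P$. A *passage* of $\alpha$ is a horizontal segment $\sigma\subset\alpha$ such that:

* $\sigma$ joins $V_{a_-}$ to $V_{a_+}$ inside a strip $H_b$ with $b$ inner;
* every lift of a gate that meets $\tilde\sigma\subset\tilde\alpha$ meets $\tilde\alpha$ exactly once.

A passage crosses every gate. Given a passage $\sigma$ and an inner letter $a$, let $\sigma_a$ be the part of $\sigma$ between $\Gamma_a^-$ and $\Gamma_a^+$. The corresponding lifts of these two gates bound a region $\Delta$ with $\Delta\cap\tilde\alpha=\tilde\sigma_a$.

The segment $\Phi(\sigma_a)$ is horizontal and joins $V_{a_-}$ to $V_{a_+}$ inside $H_a$. A lift of a gate that meets $\tilde\Phi(\tilde\sigma_a)$ cannot meet the boundary of $\tilde\Phi(\Delta)$. It therefore meets $\tilde\Phi(\tilde\alpha)$ only once. Thus each passage of $\alpha$ produces at least $N-4$ disjoint passages of $\Phi(\alpha)$.

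Start with a horizontal segment avoiding $P$ in a strip $H_b$ with $b$ inner. Extend it within $V_{a_-}$ and $V_{a_+}$ to the fixed points of $\Phi$ in these two strips. The resulting arc $\alpha$ has a passage, so $\Phi^j(\alpha)$ has at least $(N-4)^j$ disjoint passages.

The endpoints of $\Phi^j(\alpha)$ are not endpoints of gates. A lift of a gate that is crossed exactly once therefore separates the ends of the lifted arc. Hence $i(\Phi^j\alpha,\Gamma)\ge(N-4)^j$ for any gate $\Gamma$. The same lower bound holds for the boundary curve of a regular neighbourhood of $\Phi^j\alpha$, and this proves the lemma. ∎

Blow up the punctures that correspond to $\partial Y$, and extend $\phi_n$ to a homeomorphism $\Phi$ of $M$ that fixes $F$ and lies in the class $\beta_n$. Let $P$ be given by Lemmas 4.1 and 4.2. Since $\log\lambda_n\ge\chi n-o(n)$, we have for large $n$
$$h(\Phi^3,P)\ge3\log(c_0\lambda_n-4)>3an.\tag{6}$$

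For $z\in P$, choose a lift $\tilde z\in\widetilde M_*$, and let $\Psi_z$ be the lift of $\Phi^3$ that fixes $\tilde z$. Let $\widetilde Y$ be the component of the preimage of the interior of $Y$ that contains $\tilde z$. Its flat completion $Z$ has one additional point for each boundary line and each cusp of $\widetilde Y$.

Collapsing each complementary half-plane to the point of $Z$ given by its boundary line defines a map $\pi$ from $\widetilde M_*\cup\{\text{cusps}\}$ to $Z$. It semiconjugates $\Psi_z$ to a map $\psi$ of $Z$.

Let $d^s$ and $d^u$ be the pseudo-metrics on $Z$ given by the transverse measures of the vertical and horizontal foliations. A flat geodesic crosses each regular leaf at most once, so the flat distance is at most $d^s+d^u$. The map $\psi$ multiplies $d^s$ by $\lambda_n^3$ and $d^u$ by $\lambda_n^{-3}$. For all cusps $c,c'$ we have
$$d^s(\pi c,\pi c')=d_{\mu^s_n}(c,c'),\qquad d^u(\pi c,\pi c')=d_{\mu^u_n}(c,c'),\qquad (d^s+d^u)(\tilde z,\pi c)\ge\eta.\tag{7}$$

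The scaling of $d^s$ and $d^u$ shows that $\tilde z$ is the only fixed point of $\psi$. Therefore **$\Psi_z$ has $\tilde z$ as its only fixed point, and it fixes no cusp.**

## 5 Proof of the fundamental lemma

The constants $B$, $L$ and $\eta$ of Lemma 1.2, Proposition 3.1 and Lemma 4.1 do not depend on $n$. Choose an integer $r$ with
$$BL\sum_{t\ge r}e^{-\chi t/2}\le\eta/3.\tag{8}$$
Since $\mathcal G$ is compact, we can then choose $\delta>0$ and closed disks $D_i\subset U_i$, containing the points of $F$ in their interiors, such that:

* a homeomorphism that fixes $F$ and is $\delta$-close to some $g\in\mathcal G$ is isotopic to $g$ relative to $F$, and satisfies Lemma 1.2;
* a composition of at most $r$ such homeomorphisms, or of at most $r$ of their inverses, maps $D_i$ into $U_i$.

Put $D=\bigcup_i D_i$. **Neither $D$ nor $\delta$ depends on $n$.**

Let $n>r$ be large in $\mathcal N$. Let $g'_0,\dots,g'_{n-1}$ be homeomorphisms that fix $F$ and are $\delta$-close to $g_0,\dots,g_{n-1}$, and put $G=g'_{n-1}\cdots g'_0$. Choose an isotopy $(\Phi_\tau)_{\tau\in[0,1]}$ from $\Phi$ to $G$ relative to $F$. Let $\Psi_{z,\tau}$ be the lift of $\Phi_\tau^3$ obtained by continuation from $\Psi_z$. Let $X_z(\tau)\subset M_*$ be the projection of its fixed point set.

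The following lemma is a non-uniform version of Handel's global shadowing [Ha1].

**Lemma 5.1** *For every $z\in P$, the Nielsen class $X_z(1)$ is disjoint from $D$.*

*Proof.* Suppose that a fixed point $\tilde y$ of $\Psi_{z,1}$ projects into $D_i$. Let $c$ be the cusp of the component of the preimage of $D_i\setminus F$ that contains $\tilde y$.

Extend $(g'_t)$ to an $n$-periodic sequence. Choose a $3n$-periodic sequence of lifts $\tilde g_t$ with $\tilde g_{3n-1}\cdots\tilde g_0=\Psi_{z,1}$. Define $\widetilde G_t$, for $t\in\mathbb Z$, by $\widetilde G_0={\rm Id}$ and $\widetilde G_{t+1}=\tilde g_t\widetilde G_t$. Then $\widetilde G_t$ lifts a homeomorphism in the class $\gamma_t$, and the sequence $\widetilde G_t(\tilde y)$ is $3n$-periodic.

Choose, $3n$-periodically, a vertex $v_t$ of a triangle containing $\widetilde G_t(\tilde y)$. By the choice of $D$, we may take $v_t=\widetilde G_tc$ for $|t|\le r$. The cusps $c_t=\widetilde G_t^{-1}v_t$ then satisfy
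$$c_t=c\quad\text{for }|t|\le r,\qquad c_{t+3n}=\Psi_z^{-1}c_t.$$
Here we used that $\Psi_z$ and $\Psi_{z,1}$ act in the same way on cusps.

By Lemma 1.2, the cusps $\widetilde G_{t+1}c_t=\tilde g_tv_t$ and $\widetilde G_{t+1}c_{t+1}=v_{t+1}$ are joined by at most $B$ edges. So (1) gives, for every lamination $\mu$,
$$d_\mu(c_t,c_{t+1})\le B\,|\gamma_{t+1}\mu|.$$
Sum this over $t\ge r$ with $\mu=\mu^s_n$, and over $t<-r$ with $\mu=\mu^u_n$. By Proposition 3.1(ii), (7) and (8), for all $j\ge1$,
$$d^s(\pi c,\psi^{-j}\pi c)\le\eta/3,\qquad d^u(\pi c,\psi^{j}\pi c)\le\eta/3.$$
As $j\to\infty$, both $d^s(\tilde z,\psi^{-j}\pi c)$ and $d^u(\tilde z,\psi^j\pi c)$ tend to $0$. Therefore $(d^s+d^u)(\tilde z,\pi c)\le2\eta/3$, which contradicts (7). ∎

## 6 Proof of Theorem 0.1

We first carry the braid of $P$ along the isotopy. This is the unremovability principle of Asimov–Franks [AF] and Hall [Hal], which has a short proof in our situation.

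**Lemma 6.1** *There is a finite set $P'\subset{\rm Fix}(G^3)$ with $h(G^3,P')=h(\Phi^3,P)$, such that $P'$, $G(P')$ and $G^2(P')$ are disjoint from $D$.*

*Proof.* For each $\tau$, the sets $X_z(\tau)$, $z\in P$, are pairwise disjoint. Indeed, if $X_z(\tau)$ meets $X_{z'}(\tau)$, a deck transformation conjugates $\Psi_{z,\tau}$ to $\Psi_{z',\tau}$. By continuity it conjugates $\Psi_z$ to $\Psi_{z'}$. It thus sends $\tilde z$ to $\tilde z'$, and $z=z'$. In the same way, conjugating by a lift of $\Phi_\tau$ gives
$$\Phi_\tau(X_z(\tau))=X_{\Phi(z)}(\tau).\tag{9}$$

We next show that the set of pairs $(\tau,\tilde y)$ with $\Psi_{z,\tau}(\tilde y)=\tilde y$ is compact. Its projection to $M_*$ stays away from $F$, because a lift with a fixed point deep in a cusp fixes that cusp. Given a sequence $(\tau_j,\tilde y_j)$ in this set, we may therefore assume that $\tau_j\to\tau$ and $\theta_j\tilde y_j\to\tilde y$, for some deck transformations $\theta_j$.

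For large $j$, the map $\theta_j\Psi_{z,\tau}\theta_j^{-1}$ is the lift of $\Phi^3_\tau$ that fixes $\tilde y$. So for large $j,j'$, the deck transformation $\theta_j^{-1}\theta_{j'}$ commutes with $\Psi_{z,\tau}$, hence with $\Psi_z$. It then fixes $\tilde z$ and is trivial. This proves compactness.

Consider now the product of the maps $\Psi_{z,\tau}$, $z\in P$, acting on $(\widetilde M_*)^P\cong\mathbb R^{2|P|}$. Its fixed points, for $\tau\in[0,1]$, form a compact set. At $\tau=0$ there is exactly one, and it has index $\pm1$. By the Leray–Schauder continuation theorem [Br], a connected set of fixed points joins $\tau=0$ to $\tau=1$.

Each point of this connected set gives $|P|$ distinct fixed points of $\Phi^3_\tau$. The mapping class of $\Phi_\tau^3$ relative to them is locally constant up to conjugacy, so its entropy is constant. At $\tau=1$ we obtain $P'$. The last assertion follows from (9) and Lemma 5.1. ∎

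We can now finish the proof. Put $v=f_{n-1}\cdots f_0$. Let $f'_t$ be the perturbed letters, possibly equal to the $f_t$, and let $v'$ be their product.

Since $T^n\omega\to\omega$, we have $e_n\to e_0$ along $\mathcal N$. Take first $n$ large, and then the perturbation small. The configuration $e_0^{-1}v'e_0(x_*)$ is then as close to $x_*$ as we wish. It equals $p(x_*)$ for a homeomorphism $p$ that is close to the identity and supported in $D$.

Set $e'_0=e_0$ and $e'_n=e_0p$. For $0<t<n$, choose $e'_t$ close to $e_t$ with
$$e'_t(x_*)=f'_{t-1}\cdots f'_0e_0(x_*).$$
The homeomorphisms $g'_t=(e'_{t+1})^{-1}f'_te'_t$ fix $F$. Because $D$ and $\delta$ were chosen before $n$, and $E$ is compact, we can arrange that each $g'_t$ is $\delta$-close to $g_t$. Their product $G$ satisfies
$$e_0^{-1}v'e_0=pG.$$

Let $P'$ be given by Lemma 6.1. Let $(p_\tau)$ be an isotopy from the identity to $p$, supported in $D$. The $G$-orbit of $P'$ avoids $D$, so $(p_\tau G)^3$ fixes $P'$ pointwise for every $\tau$. By (6),
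$$h\big((v')^3,e_0(P')\big)=h(G^3,P')=h(\Phi^3,P)>3an.$$
The word $w=v^3$ therefore satisfies Theorem 0.1. ∎

## 7 Almost invariant cross-ratios

Let $M$ be the Riemann sphere and $k=4$. For $x\in C_4$, let $T_x$ be the torus that doubly covers the sphere with branching over the four points of $x$. Put $W_x=H_1(T_x,\mathbb R)$, with the norm $|\cdot|_x$ of the flat metric of area one. These objects depend only on the unordered set of points.

A homeomorphism $f$ induces a map $f_*:W_x\to W_{f(x)}$, defined up to sign, which preserves lattices and orientations. Essential curves of the four-punctured sphere correspond to primitive lattice vectors up to sign. Under this correspondence, $|\cdot|$ is a norm on the plane. Hence $\chi(S,K)$ is the growth rate of the operator norms of $w_*$ along $K$-paths.

A conformal structure on $W_x$ defines an elliptic curve whose $2$-torsion points are labelled by $x$, up to translation. It therefore defines a cross-ratio, and this construction is natural under $f_*$.

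Identify the sphere of cross-ratios with the unit sphere of $\mathbb R^3$, placing the three omitted values at the vertices of an equilateral triangle on the equator. Permutations of the four points then act by rotations, with no common non-zero fixed vector. The map from the hyperbolic plane of conformal structures to this sphere is the modular covering. It is Lipschitz, with a universal constant $C_1$.

**Proposition 7.1** *Let $S$ be finite and symmetric, let $a>h_{\rm per}(S)$, and let $K\subset C_4$ be compact and invariant under permutations. There is a Borel map $\xi$ from $K$ to the unit sphere, equivariant under permutations, such that*
$$|\xi(fx)-\xi(x)|\le4C_1a\qquad\text{whenever } f\in S\text{ and }x,fx\in K.$$

*Proof.* We adapt the extremal norms of Rota and Strang [RS]. For $v\in W_x$, put
$$N_x(v)=\sup e^{-a|w|}\,|w_*v|_{w(x)},$$
where the supremum runs over all $K$-paths starting at $x$, including the empty one. By Theorem 0.2 we have $\chi(S,K)<a$, so $N_x$ is a finite norm.

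If $x,fx\in K$, a path from $fx$ can be preceded by $f$, and a path from $x$ by $f^{-1}$. Hence
$$e^{-a}N_x\le N_{fx}\circ f_*\le e^aN_x.$$
Consider the quadratic form $\theta\mapsto\int_{\{N_x\le1\}}\theta(v)^2\,dv$ on the dual of $W_x$, where the lattice has covolume one. It is monotone in the unit ball of $N_x$, and homogeneous of degree four under dilations of that ball. So $f_*$ changes it by a factor between $e^{-4a}$ and $e^{4a}$.

The corresponding conformal structures are therefore at hyperbolic distance at most $4a$. Let $\xi(x)$ be the cross-ratio of the conformal structure at $x$. ∎

*Proof of Theorem 0.3.* Take $a>h_{\rm per}(S)$ and $\rho>0$. Choose a compact permutation-invariant set $K$ with $m(K)\ge1-\rho$. Extend $\xi$ by $0$ outside $K$.

By equivariance, $\int\xi\,dm=0$, and we have $\int|\xi|^2dm\ge1-\rho$. By stationarity, the probability that exactly one of $x$ and $fx$ lies in $K$ is at most $2\rho$. Applying the definition of the gap to the three coordinates of $\xi$ gives
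$$2(1-\rho)\,{\rm gap}(\nu,m)\le(4C_1a)^2+2\rho.$$
Letting $\rho\to0$ and $a\to h_{\rm per}(S)$ proves the inequality.

For the last assertion, take $m=\mu^{\otimes4}$, which is carried by $C_4$ because $\mu$ has no atoms. The representation on $L^2_0(m)$ is the tensor product of $L^2_0(\mu)$ with another unitary representation. Since $L^2_0(\mu)$ is non-amenable, such a product has no almost invariant vectors [Be]. Hence ${\rm gap}(\nu,m)>0$ for the uniform measure $\nu$ on some finite symmetric subset $S$ of the group, and so $h_{\rm per}(S)>0$. ∎
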